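\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{prob}[theo]{Problem}
\numberwithin{equation}{section}
\def\Red{\mathrm{Red}}
\def\wt{\mathrm{wt}}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Bumpless Pipedreams, Sorting Networks and\\[4pt]
Stanley's Maximization Problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Stanley asked for the growth rate of the largest principal specialization of a Schubert polynomial indexed by $S_n$, or equivalently, of the largest number of bumpless pipedreams of a permutation in $S_n$. Morales, Pak and Panova showed that the maximum over layered permutations is $2^{(0.29323\ldots+o(1))n^2}$, and simulations of Anderson, Panova and Petrov suggested that this is the true rate. We prove that it is not: for all large $n$, some permutation in $S_n$ has more than $2^{0.297n^2}$ bumpless pipedreams. The proof rests on a variational lower bound for weighted numbers of reduced words. To obtain it, we cut random sorting networks into small pieces and reassemble the pieces along the trajectories of a Newtonian flow. Sturm's comparison theorem ensures that the resulting words are nearly reduced. The same bound produces permutations with more than $2^{0.13n^2}$ EG-pipedreams.
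\end{abstract}

\section{Introduction}

Bumpless pipedreams were introduced by Lam, Lee and Shimozono \cite{LLS} as a model for the Schubert polynomials $\mathfrak S_w(x)$. They are closely tied to reduced words. The EG-pipedreams of $w$, which form a subfamily, count the Edelman-Greene coefficients \cite{EG} of $w$, and Fan, Guo and Sun \cite{FGS} matched them with the reduced word tableaux for $w$. The total number of bumpless pipedreams of $w$ is the principal specialization
\[\Upsilon_w=\mathfrak S_w(1,1,\ldots,1),\]
which Macdonald \cite{Mac} expressed as a weighted count of the reduced words of $w$.

A basic question is how large these families can be. Let $u(n)=\max_{w\in S_n}\Upsilon_w$. Up to a factor of at most $n!$, this is also the number of all bumpless pipedreams of size $n$, and the number of all reduced pipedreams of size $n$.

\begin{prob}[Stanley \cite{Sta17}]\label{PR}
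Does $n^{-2}\log_2u(n)$ converge, and if so, to what limit? Which permutations attain the maximum?
\end{prob}

The natural candidates have been the layered permutations, namely, the direct sums of decreasing permutations. Merzon and Smirnov \cite{MS} conjectured that the maximum is always attained by one of them. Morales, Pak and Panova \cite{MPP} proved that
\begin{equation}\label{layered}
\lim_{n\to\infty}\frac1{n^2}\log_2\ \max_{w\in S_n\ \mathrm{layered}}\Upsilon_w=0.29323\ldots.
\end{equation}
To our knowledge, this has remained the best lower bound in Problem \ref{PR}. An upper bound of $0.3774\ldots$ comes from alternating sign matrices, see \cite{MPPY}, and the existence of the limit is the subject of the recent preprint \cite{Ex}. Anderson, Panova and Petrov \cite{APP} found a counterexample to the conjecture of Merzon and Smirnov for $n=17$. Their simulations nevertheless suggested that the conjecture holds asymptotically, that is, that the limit in Problem \ref{PR} equals the constant in \eqref{layered}.

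In this paper, we show that the asymptotic conjecture fails as well.

\begin{theo}\label{MAIN}
We have
\[\liminf_{n\to\infty}\frac{\log_2u(n)}{n^2}>0.297.\]
Hence, for large $n$, every layered permutation $w\in S_n$ satisfies $\Upsilon_w<2^{-0.0037n^2}u(n)$.
\end{theo}

We do not determine the limit, and that part of Problem \ref{PR} remains open.

Let us outline the strategy. In a uniformly random reduced word of a decreasing permutation, the letters are distributed according to a semicircle. For a layered permutation one therefore sees a row of semicircles, and the letters near the points where two layers meet are hardly used. We show that far more general profiles can be achieved with no loss of local entropy. Call a continuous function $y\colon[0,1]\to[0,\infty)$ \emph{admissible} if
\[y(0)=y(1)=0\quad\text{and}\quad y(x)^2+x^2\ \text{is convex}.\]
A row of semicircles is admissible, and so are many profiles in which the gaps between the semicircles are filled in. We prove that every admissible $y$ satisfies
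\begin{equation}\label{var}
\liminf_{n\to\infty}\frac{\ln u(n)}{n^2}\ \ge\ \frac4\pi\int_0^1y(x)\ln\frac{e^2x}{8y(x)}\,dx.
\end{equation}
Theorem \ref{MAIN} follows by choosing for the graph of $y$ a line segment followed by a circular arc.

The permutations behind \eqref{var} are easy to describe. We release $n$ particles with suitable random positions and velocities, let them move according to $\ddot x=\pi^2y(x)y'(x)$, and record their order at time $1$. The convexity condition prevents two particles from meeting twice. In a small region of space and time, the motion is statistically the same as the motion in a random sorting network, which was described by Angel, Holroyd, Romik and Vir\'ag \cite{AHRV} and by Dauvergne \cite{Dau}. So each such region can be filled with a piece of a sorting network in very many ways. The scheme of proving a lower bound by patching local pieces is familiar from the work of Cohn, Kenyon and Propp \cite{CKP} on domino tilings. Incompressible flows were used by Kotowski and Vir\'ag \cite{KV} to count relaxed sorting networks, which are not required to be reduced.

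This paper is organized as follows. Section \ref{S2} reviews the results on reduced words and sorting networks that we need. Section \ref{S3} contains two estimates for weighted words. In Section \ref{S4}, we extract the local pieces from sorting networks. In Section \ref{S5}, we glue them along a flow and prove a general form of \eqref{var}. Section \ref{S6} applies this result to bumpless pipedreams and EG-pipedreams.

\section{Preliminaries}\label{S2}

In this section, we fix our conventions and state the known results used later. Throughout, $X$ and $\Theta$ denote independent random variables that are uniform on $[0,1]$ and $[0,2\pi]$, respectively.

\subsection{Reduced words}

A \emph{word on $n$ sites} is a sequence $a=(a_1,\ldots,a_\ell)$ of letters from $\{1,\ldots,n-1\}$. We write $|a|=\ell$. Place one particle on each of the sites $1,\ldots,n$, read $a$ from left to right, and let the letter $i$ exchange the particles on the sites $i$ and $i+1$. We say that $a$ \emph{realizes} $w\in S_n$ if the particle starting at $i$ ends at $w(i)$ for every $i$.

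Let $\ell(w)$ be the number of inversions of $w$. A word realizing $w$ is \emph{reduced} if it has length $\ell(w)$, and $\Red(w)$ denotes the set of such words. These are the reverses of the usual reduced words, which makes no difference below. We use two standard facts. First, every word realizing $w$ has a subword in $\Red(w)$. Second, by Diaconis and Graham \cite{DG},
\begin{equation}\label{DG}
\ell(w)\le\sum_{i=1}^n|w(i)-i|.
\end{equation}

\begin{theo}[Macdonald \cite{Mac}]\label{MAC}
For every permutation $w$ of length $\ell$,
\[\Upsilon_w=\frac1{\ell!}\sum_{a\in\Red(w)}a_1a_2\cdots a_\ell.\]
\end{theo}

\subsection{Random sorting networks}

A \emph{sorting network} on $N$ sites is a reduced word of $w_0=N\cdots21$. It has length $L=\binom N2$. Stanley \cite{Sta84} proved that there are $L!/\prod_{k=1}^{N-1}(2k-1)^{N-k}$ sorting networks. By Stirling's formula,
\begin{equation}\label{count}
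\frac1L\ln|\Red(w_0)|=\ln N+\frac12-2\ln2+o(1).
\end{equation}
Let $y_0(x)=\sqrt{x(1-x)}$, and let $f=\frac8\pi y_0$ be the semicircle density on $[0,1]$. Differentiating a beta integral gives
\begin{equation}\label{beta}
\int_0^1f\ln y_0\,dx=\frac12-2\ln2.
\end{equation}

Now let $a$ be a uniformly random sorting network on $N$ sites. Let $X_i(t)$ be the site reached by particle $i$ after $\lfloor tL\rfloor$ letters, divided by $N$. In the next two theorems, limits are taken in probability as $N\to\infty$, and measures converge weakly.

\begin{theo}[Angel-Holroyd-Romik-Vir\'ag {\cite[Theorems 1 and 2]{AHRV}}]\label{AHRV}
The words $(a_1,\ldots,a_{L-1})$ and $(a_2,\ldots,a_L)$ have the same law. The empirical measure of the points $(k/L,a_k/N)$, $1\le k\le L$, converges to $dt\,f(x)\,dx$.
\end{theo}

\begin{theo}[Dauvergne {\cite[Theorems 1 and 2]{Dau}}]\label{DAU}
There are random variables $A_i\in[0,\frac12]$ and $\theta_i$ such that
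\begin{equation}\label{sine}
\max_i\ \sup_{0\le t\le1}\ \bigl|X_i(t)-\tfrac12-A_i\sin(\pi t+\theta_i)\bigr|\longrightarrow0.
\end{equation}
For fixed $t$, the empirical measure of the points $(X_i(0),X_i(t))$, $1\le i\le N$, converges to the law of
\begin{equation}\label{arch}
\bigl(X,\ \tfrac12+(X-\tfrac12)\cos\pi t+y_0(X)\cos\Theta\,\sin\pi t\bigr).
\end{equation}
\end{theo}

The law in \eqref{arch} is the Archimedean measure, rescaled from $[-1,1]^2$ to $[0,1]^2$.

\section{Weighted words}\label{S3}

Fix a continuous function $\omega\colon[0,1]\to(0,\infty)$, with minimum $\omega_-$ and maximum $\omega_+$. For a word $a$ on $n$ sites and a permutation $w\in S_n$, define
\[\wt(a)=\frac1{|a|!}\prod_{k=1}^{|a|}n\,\omega\!\left(\frac{a_k}n\right)
\qquad\text{and}\qquad Z_w(\omega)=\sum_{a\in\Red(w)}\wt(a).\]
If several words use disjoint sets of letters, then the total weight of their shuffles is the product of their weights. For concatenations, the multinomial theorem gives
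\begin{equation}\label{concat}
\wt(a^1a^2\cdots a^r)\ge\prod_{j=1}^rt_j^{|a^j|}\wt(a^j)
\qquad\text{if } t_j>0\text{ and } t_1+\cdots+t_r=1.
\end{equation}

The first lemma allows us to work with words that are only nearly reduced.

\begin{lemma}\label{NEAR}
Let $w\in S_n$ and $0<\delta<1$. The words realizing $w$ with at most $\ell(w)+\delta n^2$ letters have total weight at most
\[Z_w(\omega)\exp\bigl(n^2(\delta\ln(1/\delta)+\delta\omega_+)\bigr).\]
\end{lemma}

\begin{proof}
Let $\ell=\ell(w)$. Each such word is obtained from some $a\in\Red(w)$ by inserting $d\le\delta n^2$ letters. For given $a$ and $d$, the resulting words have total weight at most
\[\wt(a)\,\frac{\ell!}{(\ell+d)!}\binom{\ell+d}d(n^2\omega_+)^d=\wt(a)\,\frac{(n^2\omega_+)^d}{d!}.\]
It remains to note that $\sum_{d\le D}z^d/d!\le\delta^{-D}e^{\delta z}$ for $z\ge0$.
\end{proof}

The second lemma says that a permutation which moves no particle far has many reduced words.

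\begin{lemma}\label{BAND}
Let $B$ be a positive integer, and let $g\in S_n$ satisfy $|g(i)-i|\le B$ for all $i$. Then
\[Z_g(\omega)\ge\left(\frac{n\,\omega_-}{4B}\right)^{\ell(g)}.\]
\end{lemma}

\begin{proof}
For $v\in S_{2B}$, Theorem \ref{MAC} and the inequality $\Upsilon_v\ge1$ give
\begin{equation}\label{block}
|\Red(v)|\ge\ell(v)!\,(2B)^{-\ell(v)}.
\end{equation}
By shuffling, \eqref{block} also holds for any direct sum of permutations of size at most $2B$.

Divide the sites into the blocks $(2kB,(2k+2)B]$. Write $g=g_2g_1$, where $g_1$ sorts the particles within each block according to their destinations under $g$. No pair of particles is inverted by both factors, so $\ell(g)=\ell(g_1)+\ell(g_2)$.

Consider a midpoint $c=(2k+1)B\le n$ of a block. The particles with destination at most $c$ include all particles of the earlier blocks and no particle of the later blocks. After $g_1$ is applied, they therefore occupy the sites $1,\ldots,c$. Hence $g_2$ preserves $\{1,\ldots,c\}$ for every such $c$, and so \eqref{block} applies to both $g_1$ and $g_2$. We obtain
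\[|\Red(g)|\ge\ell(g_1)!\,\ell(g_2)!\,(2B)^{-\ell(g)}\ge\ell(g)!\,(4B)^{-\ell(g)},\]
which implies the assertion.
\end{proof}

\section{Ballistic words}\label{S4}

In this section, we construct the local pieces. They are words that displace the particles according to an arcsine law, in the same way at all sites.

Let $\mathcal A_R$ be the law of $R\cos\Theta$. For a permutation $g$ and an interval $I$ of sites, let $\mu_I(g)$ be the empirical measure of the displacements $g(i)-i$ with $i\in I$. For probability measures $\mu$ and $\mu'$ on $\mathbb R$, let $d(\mu,\mu')$ be their Wasserstein distance, that is, the minimum of $\mathbb E|V-V'|$ over all couplings of $V\sim\mu$ and $V'\sim\mu'$. For the empirical measures of two lists of equal length, the minimum is attained by matching the lists in increasing order.

Let $\eps,\lambda>0$, and let $W$ be a multiple of a positive integer $Q$. Set $R=\lambda W$, and divide $\{1,\ldots,W\}$ into $Q$ intervals of equal size, called \emph{cells}. A word $a$ on $W$ sites realizing $g$ is called \emph{$(\eps,\lambda,Q)$-ballistic} if
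\begin{itemize}
\item[(1)] the ratio of $|a|$ to $4RW/\pi^2$ lies between $1-\eps$ and $1+\eps$;
\item[(2)] $|g(i)-i|\le R/\eps$ for all $i$;
\item[(3)] the average of $d(\mu_I(g),\mathcal A_R)$ over all cells $I$ is at most $\eps R$.
\end{itemize}
A ballistic word need not be reduced. Set
\[\rho=\frac e{2\pi}.\]

\begin{prop}\label{PATCH}
For every sufficiently small $\eps>0$, there is $\lambda_0>0$ with the following property. Fix $0<\lambda\le\lambda_0$ and an integer $Q\ge1/\lambda$. Then for every sufficiently large multiple $W$ of $Q$, there is an $\ell$ such that at least $(e^{-\eps}\rho W)^\ell$ words of length $\ell$ on $W$ sites are $(\eps,\lambda,Q)$-ballistic.
\end{prop}

\begin{proof}
Let $h=-\int_0^1f\ln f\,dx$. By \eqref{beta}, we have $h=\ln(\pi/2)-\frac12$. So \eqref{count} can be written as
\begin{equation}\label{count2}
\frac1L\ln|\Red(w_0)|=\ln N+h+\ln\rho+o(1).
\end{equation}

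Divide $[0,1]$ into $M$ equal intervals. Let $p_j$ be the integral of $f$ over the $j$-th interval, and let $r_j$ be the value of $y_0$ at its midpoint. Call $j$ \emph{interior} if $r_j\ge\eps$, and let $\eta$ be the sum of $p_j$ over the other indices. The set $\{y_0<\eps\}$ has mass $O(\eps^3)$ under $f$. So for small $\eps$ we can fix $M$ so large that
\begin{equation}\label{chooseM}
\eta\le\frac\eps4,\qquad-\sum_jp_j\ln(Mp_j)\le h+\frac\eps4,
\end{equation}
and that $|y_0(x)/r_j-1|\le\eps/4$ on the $j$-th interval whenever $j$ is interior. For interior $j$, set
\[K_j=\lceil\pi r_jM/\lambda\rceil.\]
Note that $K_j\to\infty$ as $\lambda\to0$.

Let $a$ be a random sorting network on $N=MW$ sites. The $j$-th \emph{window} consists of the sites in $((j-1)W,jW]$, and its letters are those strictly between $(j-1)W$ and $jW$. The multiples of $W$ are letters of no window. For each interior $j$, cut $a$ into $K_j$ consecutive segments whose lengths differ by at most one. In each segment, keep only the letters of the $j$-th window and subtract $(j-1)W$ from them. This produces $K_j$ words on $W$ sites, which we call \emph{pieces}.

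We claim that if $\lambda_0$ is small enough, then all pieces are ballistic with probability tending to $1$ as $W\to\infty$. The number of pieces does not depend on $W$. By the stationarity in Theorem \ref{AHRV}, it is thus enough to treat the first piece of an interior window $j$. Let $g$ be the permutation realized by this piece, and let $t=1/K_j$. Then
\begin{equation}\label{scale}
(1-t)R\le\pi r_jNt\le R.
\end{equation}
Each of the following statements holds with probability tending to $1$.

By Theorem \ref{AHRV}, the piece has $(p_jt+o(1))L$ letters. The ratio of $p_j$ to $8r_j/(\pi M)$ is within $\eps/4$ of $1$. Together with \eqref{scale}, this gives condition (1) when $\lambda_0$ is small.

Let $D=R/\eps$. By \eqref{sine} and \eqref{scale}, the position of any particle varies during the full segment by at most $\pi Nt/2+o(N)<D$. Number the sites of the window by $1,\ldots,W$, and call a site $i$ \emph{deep} if $D<i\le W-D$. Under the full segment, a trajectory that visits a deep site never leaves the window, so it is also a trajectory of the piece. Consequently, every trajectory of the piece that visits a deep site is a trajectory of the full segment. Every other trajectory of the piece stays on one side of the deep sites. In both cases the displacement is at most $D$, which is condition (2).

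Let $I$ be a cell all of whose sites are deep. The displacements on $I$ are the same under $g$ as under the full segment. By \eqref{arch}, after division by $N$ their empirical measure converges to the law of
\[\pi t\,y_0(X)\cos\Theta+O(t^2),\]
with $X$ conditioned to lie in the interval corresponding to $I$. The supports are bounded, so the convergence also holds in the metric $d$. In view of \eqref{scale} and the choice of $M$,
\[d(\mu_I(g),\mathcal A_R)\le\bigl(\eps/4+O(t/\eps)+o(1)\bigr)R\le\eps R/2\]
when $\lambda_0$ is small. The remaining cells form a fraction at most $2\lambda/\eps+2/Q\le4\lambda/\eps$ of all cells. For each of them, $d(\mu_I(g),\mathcal A_R)\le2R/\eps$ by condition (2). Hence condition (3) holds if also $\lambda_0\le\eps^3/16$. This proves the claim.

Suppose now that, for infinitely many $W$, there are fewer than $(e^{-\eps}\rho W)^\ell$ ballistic words of each length $\ell$. By the claim and Theorem \ref{AHRV}, in at least half of all sorting networks every piece is ballistic and the $j$-th window has $(p_j+o(1))L$ letters for each $j$. Such a network is determined by the following data:
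\begin{itemize}
\item the lengths of the pieces, for which there are polynomially many choices;
\item the window, if any, to which each of the $L$ letters belongs, for which there are $\exp\bigl(L(-\sum_jp_j\ln p_j+o(1))\bigr)$ choices;
\item the pieces, which have $(1-\eta+o(1))L$ letters in total;
\item the remaining letters, with at most $W$ choices for each.
\end{itemize}
Since $W=N/M$, it follows that
\[\frac1L\ln|\Red(w_0)|\le\ln N-\sum_jp_j\ln(Mp_j)+(1-\eta)(\ln\rho-\eps)+o(1).\]
Comparing with \eqref{count2} and using \eqref{chooseM}, we get
\[(1-\eta)\eps\le\eps/4+\eta\ln(1/\rho)\le\eps/2,\]
because $\ln(1/\rho)<1$. This is a contradiction.
\end{proof}

\section{Gluing along a flow}\label{S5}

For an admissible function $y$, define
\[\Phi(y,\omega)=\frac4\pi\int_0^1y(x)\ln\frac{e^2\,\omega(x)}{8\,y(x)}\,dx,\]
where the integrand is zero when $y(x)=0$. Convexity implies $y(x)^2+x^2\le x$, and so $y\le y_0\le\frac12$. The aim of this section is the following theorem.

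\begin{theo}\label{VAR}
For every admissible $y$ and every continuous $\omega\colon[0,1]\to(0,\infty)$,
\[\liminf_{n\to\infty}\frac1{n^2}\ln\max_{w\in S_n}Z_w(\omega)\ \ge\ \Phi(y,\omega).\]
\end{theo}

We may assume that $U=y^2$ is a polynomial which is positive on $(0,1)$. Indeed, let $B_k$ be the $k$-th Bernstein operator, and set
\[U_k=B_k(y^2)+\frac{x(1-x)}k.\]
Then $U_k$ is positive on $(0,1)$ and vanishes at the endpoints, and $U_k+x^2=B_k(y^2+x^2)$ is convex. Moreover, $\sqrt{U_k}\to y$ uniformly, so that $\Phi(\sqrt{U_k},\omega)\to\Phi(y,\omega)$. We keep this assumption for the rest of the section. Admissibility then gives $U''\ge-2$ on $[0,1]$.

Let $x(t)$ be the random solution of
\begin{equation}\label{newton}
\ddot x=\frac{\pi^2}2\,U'(x),\qquad x(0)=X,\qquad\dot x(0)=\pi y(X)\cos\Theta.
\end{equation}

\begin{prop}\label{FLOW}
Almost surely $x(t)$ stays in $(0,1)$, and the law of $(x(t),\dot x(t))$ does not depend on $t$. Two independent copies of $x(t)$ are in opposite orders at times $0$ and $1$ with probability $\frac8\pi\int_0^1y\,dx$.
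\end{prop}

\begin{proof}
The quantity $E(x,v)=\pi^2U(x)-v^2$, where $v=\dot x$, is conserved. It is almost surely positive at time $0$, so the particle never reaches $0$ or $1$. The pair $(x(0),\dot x(0))$ has density $1/(\pi\sqrt E)$ on the region $\{0<x<1,\ E>0\}$. The flow preserves both area and $E$, and hence it preserves this density.

Let $\tilde x(t)$ be an independent copy, built from $\tilde X$ and $\tilde\Theta$. The difference $\xi=x-\tilde x$ satisfies $\ddot\xi+q(t)\xi=0$, where
\[q(t)=-\frac{\pi^2}2\int_0^1U''\bigl(\tilde x(t)+s\,\xi(t)\bigr)\,ds\le\pi^2.\]
Almost surely, $\xi$ vanishes at no rational time. By Sturm's comparison theorem, any two zeros of $\xi$ are at distance at least $1$, so $\xi$ has at most one zero in $[0,1]$. Let $P(t)$ be the probability that $\xi(0)\xi(t)<0$. By stationarity, $P(1)=KP(1/K)$ for every positive integer $K$.

As $t\to0$, the event $\xi(0)\xi(t)<0$ forces $\tilde X-X=O(t)$. It then occurs precisely when $\tilde X-X$ lies between $0$ and $\pi t\,y(X)(\cos\Theta-\cos\tilde\Theta)+o(t)$, with a uniform error term. Since $\mathbb E|\cos\Theta-\cos\tilde\Theta|=8/\pi^2$, we conclude that
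\[P(1)=\lim_{K\to\infty}KP(1/K)=\frac8\pi\int_0^1y\,dx.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{VAR}]
Fix a small $\eps>0$, and let $\lambda_0$ be as in Proposition \ref{PATCH}. The constants implied by $O(\cdot)$ will depend only on $y$ and $\omega$. We choose integers $J$, $K$ and $Q$, in this order.

Divide $[0,1]$ into $J$ equal intervals, and let $y_j>0$ and $\omega_j$ be the values of $y$ and $\omega$ at the midpoint of the $j$-th interval. Take $J$ so large that $y$ and $\ln\omega$ vary by at most $\eps$ on each interval, and that the midpoint sums for $\int y\,dx$ and $\Phi(y,\omega)$ have error at most $\eps$. Take $K$ so large that
\[\lambda_j=\frac{\pi y_jJ}K\le\lambda_0\ \text{ for all } j,\qquad\text{and}\qquad\frac{\pi^2\max|U'|}{K}\le\eps.\]
Finally, take $Q\ge K/(\eps J)$ such that $Q\ge1/\lambda_j$ for all $j$.

Adding a bounded number of fixed points to $w$ changes $\ln Z_w(\omega)$ by $o(n^2)$. So we may let $n\to\infty$ through the multiples of $JQ$. Divide the $n$ sites into $J$ \emph{columns} of size $W=n/J$, and divide each column into $Q$ cells. Set
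\[S=n/K\qquad\text{and}\qquad R_j=\lambda_jW=\pi y_jS.\]
Then $R_j\le2S$, and each cell has at most $\eps S$ sites. The proof has four steps.

\medskip\noindent
Step 1: The permutation. Take $n$ independent solutions $x_1(t),\ldots,x_n(t)$ of \eqref{newton}. For $0\le k\le K$, let $\sigma_k(i)$ be the rank of $x_i(k/K)$ among the $n$ positions at time $k/K$. Define
\[v_k=\sigma_k\sigma_{k-1}^{-1}\qquad\text{and}\qquad w=v_K\cdots v_1=\sigma_K\sigma_0^{-1}.\]
We apply Proposition \ref{FLOW} and the law of large numbers. With probability tending to $1$, we have $\sigma_k(i)=n\,x_i(k/K)+o(n)$ uniformly in $i$ and $k$, and
\begin{equation}\label{length}
\ell(w)=n^2\left(\frac4\pi\int_0^1y\,dx+o(1)\right).
\end{equation}
Since $|\dot x|\le\pi/2$, we also have $|v_k(i)-i|\le2S$ for all $i$ and $k$.

Over a time interval of length $1/K$, the displacement of a particle differs from its initial velocity divided by $K$ by at most $\eps/(4K)$. Given that the particle starts at $x$, this velocity has the law of $\pi y(x)\cos\Theta$. Hence, with probability tending to $1$, every $k$ and every cell $I$ in the $j$-th column satisfy
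\begin{equation}\label{target}
d(\mu_I(v_k),\mathcal A_{R_j})\le\bigl(\pi\eps+\eps/4+o(1)\bigr)S\le4\eps S.
\end{equation}
Fix an outcome with all these properties.

\medskip\noindent
Step 2: The slices. By Proposition \ref{PATCH}, for each $j$ there is a set of at least $(e^{-\eps}\rho W)^{\ell_j}$ words that are $(\eps,\lambda_j,Q)$-ballistic and have a common length
\begin{equation}\label{lj}
\ell_j=(1+O(\eps))\,\frac4\pi\,y_j\,\frac{n^2}{JK}.
\end{equation}
Translate these words into the $j$-th column. A \emph{slice} is a shuffle of $J$ such words, one from each column. Let $\tau=(1-\eps)/K$. Then
\[\sum_{\text{slices }c}\tau^{|c|}\wt(c)\ \ge\ \prod_{j=1}^J\frac{(\tau\,n\,\omega_j\,e^{-2\eps}\rho W)^{\ell_j}}{\ell_j!}.\]
By \eqref{lj} and the definition of $\rho$,
\[\frac{e\,\tau\,n\,\omega_j\,\rho W}{\ell_j}=(1+O(\eps))\,\frac{e^2\omega_j}{8y_j}.\]
Stirling's formula and the choice of $J$ now give
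\begin{equation}\label{slices}
\Bigl(\sum_{\text{slices }c}\tau^{|c|}\wt(c)\Bigr)^K\ \ge\ \exp\bigl(n^2(\Phi(y,\omega)-O(\eps))\bigr).
\end{equation}

\medskip\noindent
Step 3: The corrections. Let $c$ be a slice realizing a permutation $g$, and let $1\le k\le K$. Choose a permutation $\alpha$ that preserves every cell and matches the displacements of $v_k$ on that cell with those of $g$ in increasing order. By \eqref{target} and condition (3),
\[\sum_{i=1}^n\bigl|(v_k(i)-i)-(g\alpha(i)-\alpha(i))\bigr|=\sum_{\text{cells }I}|I|\,d(\mu_I(v_k),\mu_I(g))\le6\eps Sn.\]
Define $\beta$ by $v_k=\beta g\alpha$. Since $|\alpha(i)-i|\le\eps S$, we have
\[\sum_{i=1}^n|\beta(i)-i|=\sum_{i=1}^n|v_k(i)-g\alpha(i)|\le7\eps Sn.\]
It follows from \eqref{DG} that
\begin{equation}\label{short}
\ell(\alpha)+\ell(\beta)\le8\eps n^2/K.
\end{equation}
By condition (2), neither $\alpha$ nor $\beta$ moves a particle by more than $2S+2S/\eps+\eps S$. For small $\eps$, Lemma \ref{BAND} therefore applies with some $B\le4S/\eps$. Setting $\tau'=\eps/(2K)$, we obtain
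\begin{equation}\label{cheap}
(\tau')^{\ell(\alpha)+\ell(\beta)}Z_\alpha(\omega)Z_\beta(\omega)\ \ge\ \left(\frac{\eps^2\omega_-}{32}\right)^{8\eps n^2/K}.
\end{equation}

\medskip\noindent
Step 4: The count. Choose arbitrary slices $c^1,\ldots,c^K$. Let $\alpha_k$ and $\beta_k$ be the corrections that Step 3 associates to $c^k$ and $k$, and choose arbitrary words $a^k\in\Red(\alpha_k)$ and $b^k\in\Red(\beta_k)$. The concatenation
\begin{equation}\label{word}
a^1c^1b^1\,a^2c^2b^2\cdots a^Kc^Kb^K
\end{equation}
realizes $v_K\cdots v_1=w$. By \eqref{length}, \eqref{lj} and \eqref{short}, its length is at most
\[K\sum_j\ell_j+8\eps n^2\le\ell(w)+O(\eps)n^2.\]

All our choices can be recovered from the word \eqref{word} together with the lengths of the $a^k$ and $b^k$. So each word arises at most $n^{4K}$ times. We have $K\tau+2K\tau'=1$. Thus \eqref{concat}, \eqref{slices} and \eqref{cheap} show that the distinct words of the form \eqref{word} have total weight at least
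\[n^{-4K}\exp\bigl(n^2(\Phi(y,\omega)-O(\eps\ln(1/\eps)))\bigr).\]
Applying Lemma \ref{NEAR} with $\delta=O(\eps)$, we conclude that for all large $n$,
\[\frac1{n^2}\ln Z_w(\omega)\ge\Phi(y,\omega)-O(\eps\ln(1/\eps)).\]
Letting $\eps\to0$ completes the proof.
\end{proof}

\section{The lower bounds}\label{S6}

In this section, we apply Theorem \ref{VAR} to two choices of $\omega$. The first is the weight in Macdonald's identity.

\begin{coro}\label{COR}
The inequality \eqref{var} holds for every admissible $y$.
\end{coro}

\begin{proof}
Let $\theta>0$, $\omega(x)=x+\theta$ and $k=\lceil\theta n\rceil$. Adding $k$ to every letter turns the reduced words of $w\in S_n$ into those of
\[1^k\times w=1\,2\cdots k\,(w(1)+k)\cdots(w(n)+k).\]
By Theorem \ref{MAC}, we get $Z_w(\omega)\le\Upsilon_{1^k\times w}\le u(n+k)$. Since $u(n)$ is weakly increasing, Theorem \ref{VAR} yields
\[\liminf_{n\to\infty}\frac{\ln u(n)}{n^2}\ge\frac{\Phi(y,\omega)}{(1+\theta)^2}.\]
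Now use $\omega(x)\ge x$ and let $\theta\to0$.
\end{proof}

For fixed $x$, the integrand in \eqref{var} is largest at $y=\kappa x$, where $\kappa=e/8$. We follow this line up to a certain point, and then reach $(1,0)$ along a circle.

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $m=(13/19)^2$ and $y_m(x)=\sqrt{(x-m)(1-x)}$. Since $(1-m)^2>4m\kappa^2$, the equation $y_m(x)=\kappa x$ has two roots in $(m,1)$. Let $x_1=0.542\ldots$ be the smaller one, and define
\[y(x)=\begin{cases}\kappa x,&\text{if } 0\le x\le x_1;\\ y_m(x),&\text{if } x_1\le x\le1.\end{cases}\]
The function $y^2+x^2$ is convex on $[0,x_1]$ and linear on $[x_1,1]$. Its slope jumps upward at $x_1$, because $y_m^2$ crosses $\kappa^2x^2$ from below there. So $y$ is admissible.

Put $z=y_m(x)/(\kappa x)$. The right-hand side of \eqref{var} equals $I_1+I_2+I_3$, where
\[I_1=\rho\int_0^mx\,dx,\qquad I_2=\frac4\pi\int_m^1y_m\ln\frac{e^2x}{8y_m}\,dx,\qquad I_3=\rho\int_m^{x_1}x\,(1-z+z\ln z)\,dx.\]
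First,
\[I_1=\frac{e\,m^2}{4\pi}>0.047407.\]

Next we evaluate $I_2$. Let $r=(1-\sqrt m)/(1+\sqrt m)=3/16$, and substitute
\[x=\frac{1-m}{4r}\,\bigl|1+re^{i\vartheta}\bigr|^2,\qquad0\le\vartheta\le\pi.\]
The measure $\frac4\pi y_m\,dx$ becomes $(1-m)^2/2$ times the probability measure $\frac1\pi(1-\cos2\vartheta)\,d\vartheta$. Under the latter, the series for $\ln(1+re^{i\vartheta})$ shows that $\ln x$ has mean $\ln\frac{1-m}{4r}+\frac{r^2}2$. By \eqref{beta}, the mean of $\ln y_m$ is $\ln(1-m)+\frac12-2\ln2$. Hence
\[I_2=\frac{(1-m)^2}2\left(\frac32+\frac{r^2}2-\ln(8r)\right)=\frac12\left(\frac{192}{361}\right)^2\left(\frac{777}{512}-\ln\frac32\right)>0.157292.\]

Finally, we bound $I_3$, whose integrand is nonnegative. Let $\psi(x)=\kappa^2x^2/(1-x)$ and $\Delta=\psi(m)=0.047574\ldots$. As $x$ runs from $m$ to $x_1$, the variable $s=z^2$ increases from $0$ to $1$, and
\[x=m+s\,\psi(x)\ge m+s\Delta.\]
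Both $\psi(x)$ and $x\psi(x)$ are increasing and convex on $(0,1)$, and $m\psi'(m)=\Delta\bigl(2+\frac m{1-m}\bigr)$. Therefore
\begin{align*}
x\,\frac{dx}{ds}=\frac{x\psi(x)}{1-s\psi'(x)}
&\ge\bigl(m\Delta+s\Delta(\Delta+m\psi'(m))\bigr)\bigl(1+s\psi'(m)\bigr)\\
&\ge m\Delta+s\Delta^2\left(5+\frac{2m}{1-m}\right).
\end{align*}
The integrals of $1-z+z\ln z$ over $0\le s\le1$ against $ds$ and $s\,ds$ are $\frac19$ and $\frac1{50}$, respectively. So
\[I_3\ge\rho\left(\frac{m\Delta}9+\frac{\Delta^2}{50}\left(5+\frac{2m}{1-m}\right)\right)>0.001202.\]

Altogether, $I_1+I_2+I_3>0.2059>0.297\ln2$, and the first assertion follows from Corollary \ref{COR}. The second follows by comparison with \eqref{layered}.
\end{proof}

We conclude with an application to EG-pipedreams. Let $\mathrm{EG}(w)$ be the number of EG-pipedreams of $w$. By \cite{LLS}, it is the sum of the Edelman-Greene coefficients $c_\lambda^w$, and so it is also the number of reduced word tableaux for $w$, see \cite{FGS}. This statistic was studied by Monical, Pankow and Yong \cite{MPY}.

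\begin{coro}
For all large $n$, there is a permutation $w\in S_n$ with $\mathrm{EG}(w)>2^{0.13n^2}$.
\end{coro}

\begin{proof}
Let $\ell=\ell(w)$. By Edelman and Greene \cite{EG}, we have $|\Red(w)|=\sum_\lambda c_\lambda^wf^\lambda$, where $f^\lambda\le\sqrt{\ell!}$ is the number of standard Young tableaux of shape $\lambda$. So for a constant function $\omega=t$,
\[Z_w(t)\le\mathrm{EG}(w)\,\frac{(tn)^\ell}{\sqrt{\ell!}}\le\mathrm{EG}(w)\,e^{t^2n^2/2}.\]
Let $t=0.42$ and $c=\kappa t$. Take $y=c$ on $[c,1-c]$, and complete the graph of $y$ by a quarter circle of radius $c$ at each end. Then $y$ is admissible, and \eqref{beta} gives
\[\Phi(y,t)-\frac{t^2}2=\frac4\pi\,c\,(1-2c)+c^2(1+2\ln2)-\frac{t^2}2>0.0902>0.13\ln2.\]
The assertion now follows from Theorem \ref{VAR}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP}
D. Anderson, G. Panova and L. Petrov, Computation and sampling for Schubert specializations, Proc. Natl. Acad. Sci. USA 123 (2026), e2615757123, arXiv:2603.20104.

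\bibitem{AHRV}
O. Angel, A.E. Holroyd, D. Romik and B. Vir\'ag, Random sorting networks, Adv. Math. 215 (2007), 839--868.

\bibitem{CKP}
H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001), 297--346.

\bibitem{Dau}
D. Dauvergne, The Archimedean limit of random sorting networks, J. Amer. Math. Soc. 35 (2022), 1215--1267.

\bibitem{DG}
P. Diaconis and R.L. Graham, Spearman's footrule as a measure of disarray, J. Roy. Statist. Soc. Ser. B 39 (1977), 262--268.

\bibitem{EG}
P. Edelman and C. Greene, Balanced tableaux, Adv. Math. 63 (1987), 42--99.

\bibitem{Ex}
Existence of asymptotic growth rate of principal specializations of Schubert polynomials, preprint, arXiv:2612.42408.

\bibitem{FGS}
N.J.Y. Fan, P.L. Guo and S.C.C. Sun, Bumpless pipedreams, reduced word tableaux and Stanley symmetric functions, arXiv preprint, 2018.

\bibitem{KV}
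M. Kotowski and B. Vir\'ag, Large deviations for the interchange process on the interval and incompressible flows, Geom. Funct. Anal. 32 (2022), 1357--1427.

\bibitem{LLS}
T. Lam, S. Lee and M. Shimozono, Back stable Schubert calculus, Compos. Math. 157 (2021), 883--962.

\bibitem{Mac}
I.G. Macdonald, Notes on Schubert Polynomials, Universit\'e du Qu\'ebec \`a Montr\'eal, 1991.

\bibitem{MS}
G. Merzon and E. Smirnov, Determinantal identities for flagged Schur and Schubert polynomials, Eur. J. Math. 2 (2016), 227--245.

\bibitem{MPY}
C. Monical, B. Pankow and A. Yong, Reduced word enumeration, complexity, and randomization, Electron. J. Combin. 29 (2022).

\bibitem{MPP}
A.H. Morales, I. Pak and G. Panova, Asymptotics of principal evaluations of Schubert polynomials for layered permutations, Proc. Amer. Math. Soc. 147 (2019), 1377--1389.

\bibitem{MPPY}
A.H. Morales, G. Panova, L. Petrov and D. Yeliussizov, Grothendieck shenanigans: Permutons from pipe dreams via integrable probability, arXiv:2407.21653.

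\bibitem{Sta84}
R.P. Stanley, On the number of reduced decompositions of elements of Coxeter groups, European J. Combin. 5 (1984), 359--372.

\bibitem{Sta17}
R.P. Stanley, Some Schubert shenanigans, arXiv:1704.00851.

\end{thebibliography}
\end{document}
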